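\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Equilateral triangulations of singular constant curvature surfaces and global maxima of determinants of Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp upper bound for the spectral determinant of the Friedrichs Laplacian on a flat or hyperbolic surface of any genus with equal conical singularities, divided by the determinant of the smooth constant curvature metric in the same conformal class. The bound is explicit, and it is attained exactly on the surfaces glued from equilateral triangles. In particular, the regular octahedron and icosahedron, Euclidean or hyperbolic, are the unique global maxima of the determinant among the constant curvature spheres with the same area and cone angles. The underlying inequality for the Liouville action allows unequal angles, and its extremals are precisely the Belyi curves.
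\end{abstract}

\section{Introduction}

We study global maxima of the zeta-regularized determinant of the Laplacian on moduli spaces of constant curvature surfaces with conical singularities. Osgood, Phillips, and Sarnak~\cite{OPS} proved that constant curvature maximizes the determinant among the smooth metrics of given area and conformal class, and that the hexagonal torus is the maximizer in genus one. Extremal problems over moduli spaces of higher dimension are much less understood, since neither the determinant nor the hyperbolic metric is explicit.

Using Belyi functions, Kalvin~\cite{KBelyi} evaluated the determinants of the Platonic surfaces. He also proved that the flat and hyperbolic ones are stationary points~\cite[Theorem~4.6]{KBelyi}, and later obtained similar results for the Bolza surface and Klein's quartic~\cite{KBolza}. Stationarity comes from symmetry and does not tell the type of the stationary point. A global maximum is identified in~\cite{KBelyi} only for flat spheres with four cone angles $\pi$, where the determinant reduces to the Dedekind eta function.

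In this paper we prove an inequality that holds on the entire moduli space of genus $g$ surfaces with $n$ marked points. It bounds the ratio of two determinants: that of the flat or hyperbolic metric with equal cone angles at the marked points, and that of the smooth constant curvature metric. Equality holds exactly when the marked points are the vertices of an equilateral triangulation. In genus zero the denominator is a constant, so the regular tetrahedron, octahedron, and icosahedron are unique global maximizers. In higher genus the maximizers of the ratio include all Hurwitz curves, all Fermat curves, and the modular curves $X(N)$, with their natural marked points. We do not treat positively curved conical metrics, and we make no claim about the maxima of the smooth determinant itself.

The main step is to transplant the exact solution of the Liouville equation from one right triangle to the Voronoi cells of an arbitrary surface. The use of Voronoi cells and Euler's formula goes back to Fejes T\'oth~\cite{FT}, and moving sectors of a symmetric function by rotations is the idea of Dubinin's dissymmetrization~\cite{Dub}. The closest earlier results concern the planar Coulomb energy. The Sandier--Serfaty conjecture~\cite{SS} on the optimality of the triangular lattice was recently proved by OpenAI~\cite{OAI}, and rigidity was obtained by Muratov and Simon~\cite{MS2}; see also~\cite{MS1}. These proofs localize the problem to Voronoi cells and conclude by interval arithmetic. Comparison potentials transplanted along rays and signed right triangles appear in~\cite{MS1,MS2}. Our equation is nonlinear, and the surfaces are curved and singular. We therefore need a transplantation whose optimality follows from monotonicity, uniformly in the angles. No machine computation is used.

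Section~\ref{S2} contains the setting and the main results, Theorems~\ref{main} and~\ref{action}. In Section~\ref{S3} we construct the transplantation and prove Theorem~\ref{action}. In Section~\ref{S4} we deduce Theorem~\ref{main}; the sphere requires an additional argument. Examples and applications are collected in Section~\ref{S5}.

\section{Preliminaries and main results}\label{S2}

\subsection{Equilateral triangulations}

Let $X$ be a compact Riemann surface of genus $g$ with $n\geq1$ distinct marked points $p_1,\dots,p_n$. Assume that
$$
d:=6(2g-2+n)>0,
$$
and let $\pmb N=\sum N_j\cdot p_j$ be a divisor with positive real weights and $\sum N_j=d$. For $0<\theta\leq\pi/6$ there is a unique conformal metric $m_\theta$ on $X$ of area $2d$ and constant curvature that has cone angle $2\theta N_j$ at each $p_j$, see~\cite{Tr}. By the Gauss--Bonnet theorem its curvature is $\theta-\pi/6$.

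For $0<\theta\leq\pi/3$ let $T_\theta$ be the unit area geodesic triangle of curvature $\theta-\pi/6$ with vertices $p,o,v$ and corresponding angles $\theta,\pi/2,\pi/3$. We identify these triangles with one another by the conformal maps preserving the vertices. Six copies of $T_\theta$ placed around $v$ form an equilateral triangle with angles $2\theta$.

We call $(X,\pmb N)$ \emph{equilateral} if $\pmb N$ is the polar divisor of a meromorphic function $f$ such that all zeros of $f$ are triple and all zeros of $f-1$ are double. By the Riemann--Hurwitz formula, $f$ is then a Belyi function. Equivalently, for one and hence for every $\theta$, the surface $(X,m_\theta)$ is glued edge to edge from $d/3$ of the above equilateral triangles and has vertex set $\{p_j\}$, cf.~\cite{VS}. In this case $N_j$ is the valence of $p_j$, and $m_\theta$ is the pullback by $f$ of the metric of the double of $T_\theta$.

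Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$ and $a=\theta/\pi$, and define
\begin{equation}\label{lambda}
\lambda(\theta)=\frac1{2\theta}\log\frac{2\,\gamma(\frac a2+\frac1{12})\,\gamma(\frac a2+\frac5{12})\,\gamma(\frac a2+\frac7{12})\,\Gamma(\frac{11}{12}+\frac a2)}{\pi a^2\gamma(a)^2\,\Gamma(\frac{13}{12}-\frac a2)}.
\end{equation}
If $z$ maps $T_\theta$ conformally onto a half-plane and sends $p,o,v$ to $0,1,\infty$, then the distance to $p$ is $e^{\theta\lambda(\theta)}|z|^{\theta/\pi}(1+o(1))$ as $z\to0$. This is the formula for $\Psi(a-1,-\frac12,-\frac23)$ in~\cite[Sections~2.1 and~5.1]{KBelyi}, rescaled to a double triangle of area $2$. Our bounds are expressed through
\begin{equation}\label{Lambda}
\Lambda(\theta_1,\theta_2)=2\int_{\theta_1}^{\theta_2}\Bigl(t\bigl(\lambda(t)-\lambda(\theta_1)\bigr)+\log\frac t{\theta_1}\Bigr)dt .
\end{equation}

\subsection{Determinants of Laplacians and Liouville action}

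A conical singularity of order $\beta$ has angle $2\pi(\beta+1)$. As in~\cite{KJFA}, we set
$$
\mathcal C(\beta)=2\zeta_B'(0;\beta+1,1,1)-2\zeta_R'(-1)-\frac{\beta^2\log2}{6(\beta+1)}-\frac\beta{12}+\frac12\log(\beta+1),
$$
where $\zeta_B$ and $\zeta_R$ are the Barnes double and the Riemann zeta functions. The zero eigenvalue is omitted from all determinants.

\begin{theorem}[Sharp bound for the determinant]\label{main}
Let $n\geq4$ if $g=0$, and let $\beta\in(-1,0)$ satisfy $2-2g+n\beta\leq0$. Let $\Delta_\beta$ be the Friedrichs Laplacian of the constant curvature conformal metric on $X$ with singularities of order $\beta$ at $p_1,\dots,p_n$. Let $\Delta_0$ be the Laplacian of a smooth constant curvature conformal metric, and let both metrics have area $2d$. Then, with $N=d/n$,
\begin{equation}\label{ineq}
\log\frac{\det\Delta_\beta}{\det\Delta_0}\leq\frac d{6\pi}\,\Lambda\Bigl(\frac{\pi(\beta+1)}N,\frac\pi N\Bigr)-n\,\mathcal C(\beta)-\frac{n\beta^2\log(\beta+1)}{6(\beta+1)}.
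\end{equation}
Equality holds if and only if $(X,\sum N\cdot p_j)$ is equilateral.
\end{theorem}

The choice of the area is immaterial. Multiplying a metric by $c$ adds $-\zeta(0)\log c$ to the logarithm of the determinant, and the value $\zeta(0)$ of the spectral zeta function depends only on $g$, $n$, and $\beta$~\cite[Corollary~1.2]{KJFA}.

Now let the weights be arbitrary. For $\theta_1<\theta_2$ denote by $m_i$, $K_i$, and $dA_i$ the metric $m_{\theta_i}$, its curvature, and its area element. Write $m_2=e^{-2u}m_1$, and let $r$ be the $m_1$-distance to the set $\{p_j\}$. Near $p_j$ we have
\begin{equation}\label{asym}
u=-\kappa\log r+u_j+o(1),\qquad \kappa=\theta_2/\theta_1-1.
\end{equation}
Put $\bar u=d^{-1}\sum N_ju_j$. The relative Liouville action (per triangle) is
\begin{equation}\label{L}
L_X(\theta_1,\theta_2)=-\frac1{2d}\Bigl(K_1\int_Xu\,dA_1+K_2\int_Xu\,dA_2\Bigr)-(\theta_2-\theta_1)\bar u .
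\end{equation}

\begin{theorem}[Sharp bound for the Liouville action]\label{action}
For every $(X,\pmb N)$ and all $0<\theta_1<\theta_2\leq\pi/6$ we have
$$
L_X(\theta_1,\theta_2)\leq\Lambda(\theta_1,\theta_2).
$$
Equality holds if and only if $(X,\pmb N)$ is equilateral.
\end{theorem}

\section{Proof of the bound for the Liouville action}\label{S3}

\subsection{Reduction to a test function}

Gradients and the operator $\nabla^2=\operatorname{div}\operatorname{grad}$ refer to $m_1$. The function $u$ satisfies the Liouville equation
\begin{equation}\label{Liou}
\nabla^2u=D(u):=K_2e^{-2u}-K_1=\tfrac12F'(u),\qquad F(u):=-2K_1u-K_2e^{-2u}.
\end{equation}
Write $T=T_{\theta_1}$, and let $e^{-2U}$ be the conformal factor of $T_{\theta_2}$ with respect to $T$. Then $U$ solves~\eqref{Liou} with the Neumann condition. It extends smoothly by reflection across the sides and the vertices $o,v$, and $U=-\kappa\log r+U_p+O(r^2)$ near $p$; this expansion can be differentiated. Define $L_T$ by~\eqref{L} with $X,2d,u,\bar u$ replaced by $T,1,U,U_p$. For equilateral pairs $u$ is the pullback of $U$, and therefore $L_X=L_T$.

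Fix a local parameter $z$ at each $p_j$. Write the $m_\theta$-distance to $p_j$ as $e^{\theta\lambda_j(\theta)}|z|^{\theta N_j/\pi}(1+o(1))$, and put $\lambda_X=d^{-1}\sum N_j\lambda_j$. Then
\begin{equation}\label{ubar}
\bar u=\theta_2\bigl(\lambda_X(\theta_1)-\lambda_X(\theta_2)\bigr)-\log(\theta_2/\theta_1).
\end{equation}

\begin{lemma}\label{cocycle}
For $\theta_1<\theta_2<\theta_3$ we have
\begin{equation}\label{coc}
\begin{aligned}
L_X(\theta_1,\theta_3)={}&L_X(\theta_1,\theta_2)+L_X(\theta_2,\theta_3)\\
&-(\theta_3^2-\theta_2^2)\bigl(\lambda_X(\theta_1)-\lambda_X(\theta_2)\bigr)+2(\theta_3-\theta_2)\log(\theta_2/\theta_1).
\end{aligned}
\end{equation}
This also holds for $\theta_3>\pi/6$ whenever a metric $m_{\theta_3}$ exists. The function $\lambda_X$ is smooth on $(0,\pi/6]$, and on that interval $L_X$ is given by~\eqref{Lambda} with $\lambda_X$ in place of $\lambda$. On $(0,\pi/3]$ we have $L_T=\Lambda$.
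\end{lemma}

\begin{proof}
Let $m_k=e^{-2u_{ik}}m_i$. Near $p_j$,
$$
u_{ik}=(\theta_i-\theta_k)\frac{N_j}\pi\log|z|+\mu_i-\mu_k+o(1),\qquad \mu_i=\theta_i\lambda_j(\theta_i)+\log\theta_i .
$$
With bars denoting weighted means over $j$, Green's formula gives
$$
\frac1{2d}\int_X(u_{23}\nabla^2u_{12}-u_{12}\nabla^2u_{23})\,dA_1=(\bar\mu_1-\bar\mu_2)(\theta_2-\theta_3)-(\bar\mu_2-\bar\mu_3)(\theta_1-\theta_2).
$$
Since $u_{13}=u_{12}+u_{23}$ and $\nabla^2u_{ik}\,dA_1=K_k\,dA_k-K_i\,dA_i$, the left side is the contribution of the integrals in~\eqref{L} to $L_X(\theta_1,\theta_3)-L_X(\theta_1,\theta_2)-L_X(\theta_2,\theta_3)$. Using~\eqref{ubar} for the other terms, we get~\eqref{coc}.

Write $m_\theta$ as $e^{2(\theta\xi-\xi_0+f_\theta)}$ times a smooth metric, where $\xi$ and $\xi_0$ are smooth away from the marked points and equal $\frac{N_j}\pi\log|z|$ and $\log|z|$ near $p_j$. Locally in $\theta$, the weight $e^{2(\theta\xi-\xi_0)}$ is a smooth $L^s$-valued function of $\theta$ for some $s>1$. The linearization of the Liouville equation with normalized area has the quadratic form
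$$
\int_X\Bigl(|\nabla f|^2-2(\theta-\pi/6)(f-\operatorname{mean}f)^2\Bigr)dA
$$
in the metric $m_\theta$. For $\theta\leq\pi/6$ it is positive modulo constants. By the implicit function theorem, $f_\theta\in W^{2,s}\subset C^0$ is smooth in $\theta$, and so is $\lambda_X$.

Consequently, if $\theta_2-\theta_1=\epsilon$, then $u=O(\epsilon(1+|\xi|))$ and $\bar u=O(\epsilon)$. As the two areas are equal,
$$
\int u\,(dA_1+dA_2)=\int(u+ue^{-2u}+e^{-2u}-1)\,dA_1=O(\epsilon^2).
$$
Hence $L_X(\theta,\theta+\epsilon)=O(\epsilon^2)$ locally uniformly. Summing~\eqref{coc} over a fine partition gives the integral formula. The same proof applies to the triangle, whose metric depends smoothly on $\theta\in(0,\pi/3]$ through the Schwarz triangle function~\cite[Appendix]{K3}.
\end{proof}

A \emph{test function} is a locally Lipschitz function on $X\setminus\{p_j\}$ with asymptotics of the form~\eqref{asym}, where the gradient of the remainder is $O(r^{\epsilon-1})$ for some $\epsilon>0$. The local normal form of constant curvature conical metrics shows that $u$ is a test function. For a test function $\hat u$ put
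$$
\mathcal S_X[\hat u]=\lim_{\epsilon\to0}\Bigl(\int_{r>\epsilon}\bigl(|\nabla\hat u|^2+F(\hat u)\bigr)dA_1+2d\theta_1\kappa^2\log\epsilon\Bigr)-4d\theta_1\kappa\,\bar{\hat u},
$$
and define $\mathcal S_T[U]$ in the same way, with $2d$ replaced by $1$. Integration by parts gives
\begin{gather}
\mathcal S_X[u]=2d(L_X-K_2),\qquad \mathcal S_T[U]=L_T-K_2,\label{SL}\\
\mathcal S_X[u+f]-\mathcal S_X[u]=\int_X|\nabla f|^2dA_1-K_2\int_X(e^{-2f}-1+2f)\,dA_2 .\label{var}
\end{gather}

For the rest of this section we write $\theta=\theta_1$ and consider two cases:
\begin{itemize}
\item[(a)] $\theta<\theta_2\leq\pi/6$, so that $K_1<0$ and $K_2\leq0$;
\item[(b)] $\theta=\pi/6<\theta_2\leq\pi/3$, so that $K_1=0<K_2$. Here we allow the flat triangle $T$ to be dilated to any area $|T|$, while $T_{\theta_2}$ is kept fixed.
\end{itemize}
Case (b) is needed for the sphere. Let $\sn r=\sinh(\sqrt{-K_1}\,r)/\sqrt{-K_1}$ in case (a) and $\sn r=r$ in case (b), and let $\cs=\sn'$. Put
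$$
h_0=|po|,\qquad R=|pv|,\qquad \ell=|ov|.
$$
We use Fermi coordinates $(y,x)$ along the line $po$. The metric is $\cs^2x\,dy^2+dx^2$, and $p=(0,0)$, $o=(h_0,0)$, $v=(h_0,\ell)$. Let $E(x)$ be the value of $|\nabla U|^2+F(U)$ at the point $(h_0,x)$ of the side $ov$, and define the constant $A$ by
\begin{equation}\label{A}
\int_0^\ell(E(x)-A)\cs x\,dx=0 .
\end{equation}

\begin{proposition}\label{trans}
In cases {\rm(a)} and {\rm(b)} there is a test function $\hat u$ on $(X,m_1)$ such that
$$
\mathcal S_X[\hat u]\leq2d\bigl(\mathcal S_T[U]+A(1-|T|)\bigr).
$$
The inequality is strict unless $(X,\pmb N)$ is equilateral.
\end{proposition}

Theorem~\ref{action} follows at once. Indeed, in case (a) we have $|T|=1$, and~\eqref{var} gives $\mathcal S_X[u]\leq\mathcal S_X[\hat u]$. By~\eqref{SL} and Lemma~\ref{cocycle}, $L_X\leq L_T=\Lambda$, with equality exactly for equilateral pairs. The proof of the proposition requires three lemmas.

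\subsection{Energy density on the triangle}

For related distortion estimates for conformal maps of triangles, see~\cite{BC}.

\begin{lemma}\label{density}
The function $E$ is strictly decreasing on $[0,\ell]$, and $|\nabla U|^2+F(U)\geq E(x)$ at every point $(y,x)$ of $T$.
\end{lemma}

\begin{proof}
The assertions are unaffected by rescaling either metric. We take $K_1=-1$ in case (a) and $K_2=1$ in case (b). We have $D=D(U)>0$. This is clear if $K_2\geq0$. If $K_2<0$, then $D$ increases with $U$ and is nonnegative where $U$ is minimal, and the strong maximum principle makes it positive.

\emph{Step 1: the Hessian.} Parametrize $T$ conformally by the half-strip $0<\Re\zeta<\pi/2$, $\Im\zeta>0$, so that $v,o,p$ correspond to $0,\pi/2,i\infty$. By reflection, the Schwarzian derivative of the developing map of $T_{\theta_i}$ is even and $\pi$-periodic. Its behaviour at the vertices shows that it equals
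$$
\frac5{18\sin^2\zeta}+\frac{2\theta_i^2}{\pi^2}.
$$
For a constant curvature metric $e^{2\phi}|d\zeta|^2$ this Schwarzian is $2(\phi_{\zeta\zeta}-\phi_\zeta^2)$. Subtracting the two identities, we obtain
\begin{equation}\label{hess}
\Hess U+dU\otimes dU=\Re q+\tfrac12\bigl(D+|\nabla U|^2\bigr)m_1,\qquad q=-c\,d\zeta^2,
\end{equation}
where $c=2(\theta_2^2-\theta_1^2)/\pi^2>0$. Write $m_1=\nu^2|d\zeta|^2$ and $Q=|q|=c\nu^{-2}$. For derivatives in arc length along the sides, \eqref{hess} gives
\begin{equation}\label{sides}
U''+\tfrac12U'^2=\tfrac12D+Q\ \text{ on }po,\ pv,\qquad U''+\tfrac12U'^2=\tfrac12D-Q\ \text{ on }ov.
\end{equation}

\emph{Step 2: on $ov$, the function $Q(x)$ is decreasing and concave.} Put $Y=\nu^{-1/2}$ on $0<\zeta\leq\pi/2$. The chain rule for the Schwarzian gives
$$
Y_{\zeta\zeta}=-VY,\qquad V=\frac5{36\sin^2\zeta}+\frac{\theta^2}{\pi^2}-\frac{K_1\nu^2}4>0,\qquad Y_\zeta(\pi/2)=0 .
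$$
Thus $Y_\zeta>0$ on $(0,\pi/2)$, and $\nu$ decreases in $\zeta$. The function $Y_0=\sin^{1/6}\zeta$ solves the same equation with $V_0=5/(36\sin^2\zeta)+1/36$, and $V-V_0$ is nonincreasing.

The Wronskian $Y_\zeta Y_0-YY_{0,\zeta}$ vanishes at $\pi/2$. It also vanishes at $0$, since $\nu=\mathrm{const}\cdot\zeta^{-1/3}(1+O(\zeta^{4/3}))$. Its derivative $(V_0-V)YY_0$ can change sign only from minus to plus, so the Wronskian is nonpositive. Hence $0<Y_\zeta/Y\leq\frac16\cot\zeta$. Since $Q=cY^4$ and $\partial_x=-Y^2\partial_\zeta$, we get
$$
Q'(x)<0,\qquad Q''(x)=4cY^6(5Y_\zeta^2-VY^2)<0\qquad(0<x<\ell).
$$

\emph{Step 3: estimates on $ov$.} Put $w(x)=-U_x(h_0,x)$ and $t(x)=\cs'x/\cs x$. We claim that
\begin{equation}\label{west}
w>0,\qquad w'<D,\qquad w(w+t)\leq D\qquad(0<x<\ell).
\end{equation}
This gives $E'=-2w(D-w')<0$, which is the first assertion.

By symmetry $\nabla U$ vanishes at $o$ and $v$. So~\eqref{sides} reads
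\begin{equation}\label{w}
w'=Q-\tfrac12(D-w^2),\qquad w(0)=w(\ell)=0 .
\end{equation}
Let $s\in[0,\ell_2]$ be the $m_2$-arc length, $ds=e^{-U}dx$. Differentiating~\eqref{w}, we find
\begin{equation}\label{wss}
w_{ss}+K_2w=e^{2U}Q'<0 .
\end{equation}
In case (b), $\cos\ell_2=\cos\theta_2/\sin\frac\pi3\geq1/\sqrt3$, so $\ell_2<1$. In both cases the maximum principle now gives $w>0$. By Step 2 and~\eqref{w},
\begin{equation}\label{Qmax}
Q\leq Q(0)\leq\frac2\ell\int_0^\ell Q\,dx=\frac1\ell\int_0^\ell(D-w^2)\,dx\leq\max_{ov}D .
\end{equation}

In case (a), $\cosh\ell=\cos\theta/\sin\frac\pi3<2/\sqrt3$, so $\ell<0.55$ and $t<1/2$. Moreover, $D\leq1$ and $D'=-2(1-D)w\leq0$. From $w'\geq-D/2$ we get $w\leq D(\ell-x)/2\leq0.275D$, and the last inequality in~\eqref{west} follows. Next, $-D'\leq D(\ell-x)$, so $\max D\leq e^{\ell^2/2}D<1.17D$. Therefore $w'\leq(1.17-0.5+0.04)D<D$.

In case (b), put $\psi=e^{-U}$ and rescale the flat metric so that $\psi(v)=1$. Then $D=\psi^2$ and $\psi_s=w$, so $\psi$ increases from $k:=\psi(o)$ to $1$. By~\eqref{w}, \eqref{wss}, and~\eqref{Qmax},
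$$
-\tfrac12\leq w_s\leq w_s(0)\leq\frac1k-\frac k2 .
$$
The lower bound gives $w\leq(\ell_2-s)/2$ and $1-k=\int w\,ds<1/4$. The upper bound is then less than $1$. Hence $w\leq\min\{s,(\ell_2-s)/2\}$ and $1-k<1/6$. Now $k^2>2/3$, so $w_s<k$ and $w'=\psi w_s<D$. Finally, $w^2<1/4<D$ and $t=0$. This proves~\eqref{west}.

\emph{Step 4: the interior.} By~\eqref{sides}, $e^{U/2}$ is convex along $po$ and $pv$. As $\nabla U$ vanishes at $o$ and $v$, the function $U$ decreases away from $p$ on both sides. Thus $U_y\leq0$ on $\partial T$ and near $p$. Since $\partial_y$ is a Killing field, $\nabla^2U_y+2K_2e^{-2U}U_y=0$. The first Dirichlet eigenvalue of $T_{\theta_2}$ exceeds $2K_2$; in case (b) this holds because the triangle is a proper part of a hemisphere. Hence $U_y\leq0$ in $T$.

A Killing field is holomorphic, so $\Re q(\partial_y,\cs x\,\partial_x)$ is a harmonic function. It vanishes on $po$ and $ov$. On $pv$ it equals $Q\cs x\sin2\chi\geq0$, where $\chi$ is the acute angle between $pv$ and $\partial_y$. It is $O(r^{-2})$ at $p$, where the angle is at most $\pi/6$. By the Phragm\'en--Lindel\"of principle it is nonnegative in $T$. The mixed component of~\eqref{hess} therefore gives
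$$
\partial_y\bigl(e^U(t-U_x)\bigr)=-e^U(U_{xy}-tU_y+U_xU_y)\leq0 .
$$
Fix $x$ and put $U_0=U(h_0,x)$. We have shown that $U\geq U_0$ and
$$
-U_x\geq\omega(U):=(w+t)e^{U_0-U}-t .
$$
The function $e^{2U}D(U)$ is nondecreasing in $U$, and $\omega_+\leq we^{U_0-U}$ for $U\geq U_0$. By~\eqref{west},
$$
\frac d{dU}\bigl(\omega_+^2+F\bigr)=2D(U)-2\omega_+(\omega+t)\geq2e^{2(U_0-U)}\bigl(D(U_0)-w(w+t)\bigr)\geq0 .
$$
Hence $|\nabla U|^2+F(U)\geq\omega_+(U)^2+F(U)\geq w^2+F(U_0)=E(x)$.
\end{proof}

\subsection{Contribution of a right triangle}

Let $(r,\tau)$ be polar coordinates at $p$ with $\tau=0$ on $po$. Then $\sn x=\sn r\sin\tau$, and $T$ is the part $r\leq\rho(\tau)$ of the sector $0\leq\tau\leq\theta$. Extend $U$ to the rest of the sector by the formula $U(h_0,\min\{x,\ell\})$, and put
$$
W(x)=E(\min\{x,\ell\})-A .
$$
Both functions are $C^1$, and $W(0)>0>W(\ell)$. By Lemma~\ref{density},
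\begin{equation}\label{model}
|\nabla U|^2+F(U)-A\geq W\ \text{ in }T,\quad\text{with equality outside }T.
\end{equation}

For $0<h\leq r$ let $\varphi_h(r)$ be the angle between the leg $h$ and the hypotenuse $r$ of a right triangle, and let $r_h(\varphi)$ be the inverse function. We have $\partial_r\varphi_h=\tan\alpha/\sn r$, where $\sin\alpha=\sn h/\sn r$. Thus
\begin{equation}\label{slope}
\partial_r\varphi_h(r)\ \text{ increases with }h .
\end{equation}
Put $\tau_*(r)=\varphi_{h_0}(r)$ for $h_0\leq r\leq R$ and $\tau_*(r)=0$ for $r<h_0$. For $r\leq R$, the point $(r,\tau)$ of the sector lies in $T$ if and only if $\tau\geq\tau_*(r)$.

The energy of a ray is
$$
J(r,\tau)=\lim_{\epsilon\to0}\Bigl(\int_\epsilon^r\bigl(|\nabla U|^2+F(U)-A\bigr)\sn s\,ds+\kappa^2\log\epsilon\Bigr)-B,
$$
where the integrand is evaluated at $(s,\tau)$, and the constant $B$ is fixed by $J(R,\theta)=0$. Define also
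\begin{gather*}
b(\tau)=2\int_0^{\rho(\tau)}\frac{U_\tau^2}{\sn s}\,ds,\qquad P(\tau)=J(\rho(\tau),\tau)-b(\tau),\qquad C=\int_0^\theta P\,d\tau,\\
j(r,\tau)=P(\tau)+\int_{\rho(\tau)}^rW\sn s\,ds .
\end{gather*}
By~\eqref{model} and the Neumann condition,
\begin{equation}\label{Jj}
J(r,\tau)\leq j(r,\tau)+b(\tau),\qquad b\geq0,\qquad b(0)=b(\theta)=0 .
\end{equation}

\begin{lemma}\label{ray}
We have $P>0$ on $[0,\theta)$, and $j(r,\theta)<0=j(R,\theta)$ for $r>R$. For $r\leq R$, the function $j(r,\cdot)$ is nonincreasing on $[0,\tau_*(r)]$ and nondecreasing on $[\tau_*(r),\theta]$. In particular, $j\geq0$ for $h_0\leq r\leq R$.
\end{lemma}

\begin{proof}
In $T$, equation~\eqref{Liou} gives
$$
\partial_\tau\Bigl[\Bigl(U_r^2-\frac{U_\tau^2}{\sn^2r}+F(U)\Bigr)\sn r\Bigr]=2\partial_r(\sn r\,U_rU_\tau).
$$
On $ov$ the Neumann condition reads $U_r=\rho'U_\tau/\sn^2\rho$. Integrating in $r$, we get
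\begin{equation}\label{P}
P'(\tau)=W\sn\rho\cdot\rho' .
\end{equation}
Since $P(\theta)=0$ and $\sn\rho\,d\rho=\cs h_0\sn x\,dx$ on $ov$, we have $P=-\cs h_0\int_x^\ell W(s)\sn s\,ds$. By~\eqref{A} and the monotonicity of $W$, the integral $\int_x^\ell W(s)\cs s\,ds$ is zero for $x=0$ and negative for $0<x<\ell$. As $\sn/\cs$ is increasing, integration by parts shows that $P>0$ for $x<\ell$.

The assertion on $j(r,\theta)$ follows from $W(\ell)<0$. Finally, \eqref{P} gives $j_\tau=\int_{\rho(\tau)}^r\partial_\tau W\sn s\,ds$, and $\partial_\tau W\leq0$.
\end{proof}

We transplant $U$ to a right triangle with leg $h$ and hypotenuse $r\leq R$ by the rotation that takes the ray of a given \emph{phase} $\tau\in[0,\theta]$ to the hypotenuse. Any remaining angle is filled with copies of the ray of phase $0$. The corresponding cost is
$$
c(h,r,\tau)=\int_0^{\varphi_h(r)}j\bigl(r_h(\varphi),(\tau-\varphi_h(r)+\varphi)_+\bigr)\,d\varphi .
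$$
Put
$$
\Phi(h)=c(h,R,\theta),\qquad \tau_h(r)=\bigl(\theta-\varphi_h(R)+\varphi_h(r)\bigr)_+ .
$$
Then $\Phi(h_0)=C$. By~\eqref{slope}, $\tau_h(r)$ is nonincreasing in $h$; in particular $\tau_h\geq\tau_*$ for $h<h_0$, and $\tau_h\leq\tau_*$ for $h\geq h_0$. Call $(h,r,\tau)$ \emph{admissible} if
$$
0<h<h_0,\qquad h\leq r\leq R,\qquad \tau_*(r)\leq\tau\leq\tau_h(r).
$$
Again by~\eqref{slope}, admissibility is preserved if $h$ is decreased. It is also preserved if $(r,\tau)$ is replaced by $(s,(\tau-\varphi_h(r)+\varphi_h(s))_+)$ with $h\leq s\leq r$.

\begin{lemma}\label{cost}
\begin{enumerate}
\item If $0<h<R$ and $h\neq h_0$, then $\Phi(h)<C$.
\item If $(h,r,\tau)$ is admissible, then $c(h,r,\tau)<C$.
\item If $(h,r,\tau)$ is admissible and $0<\tilde h<h$, then $c(\tilde h,r,\tau)-c(h,r,\tau)<C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h<r$. Parametrize the second leg by the distance $\sigma\in[0,\sigma_0]$ from the right angle, and put $\eta=\varphi_h(r)-\tau$. Below, $W$ and $j$ are evaluated at $(r_h(\varphi),(\varphi-\eta)_+)$. At this point
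\begin{equation}\label{x}
\sn x=(\cos\eta\sn\sigma-\sin\eta\sn h\cs\sigma)_+ .
\end{equation}

Vary $h$ with $r$, $\tau$, and the position of the hypotenuse fixed. The second leg then turns about its endpoint with normal velocity $\sn(\sigma_0-\sigma)/\sn\sigma_0$, and
$$
k:=-\partial_h\varphi_h(r)=\frac{\cs\sigma_0}{\cs h\sn\sigma_0}>0 .
$$
Since $j_r=W\sn r$, we obtain
\begin{equation}\label{dc1}
\partial_hc=\int_0^{\sigma_0}W\,\frac{\sn(\sigma_0-\sigma)}{\sn\sigma_0}\,d\sigma-k\,j\bigl(h,(-\eta)_+\bigr).
\end{equation}
Along the leg, $dj=W\cs h\sn\sigma\,d\sigma+j_\tau\,d(\varphi-\eta)_+$. For $(r,\tau)=(R,\theta)$ the function $j$ vanishes at the endpoint, so~\eqref{dc1} becomes
\begin{equation}\label{dc2}
\Phi'(h)=\int_0^{\sigma_0}W\cs\sigma\,d\sigma+k\int j_\tau\,d(\varphi-\eta)_+ .
\end{equation}

For an admissible triple we have $\eta\geq0$ and $x\leq\ell$, and by~\eqref{x} the ratio $\sn x/\sn\sigma$ is nondecreasing. Thus $\sn x\leq\sn\ell\,\sn\sigma/\sn\sigma_1$ whenever $\sigma\leq\sigma_1\leq\sigma_0$. As $W$ is decreasing,
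\begin{equation}\label{partial}
\int_0^{\sigma_1}W\cs\sigma\,d\sigma\geq\frac{\sn\sigma_1}{\sn\ell}\int_0^\ell W(x)\cs x\,dx=0\qquad(0<\sigma_1\leq\sigma_0).
\end{equation}
The inequality is strict if $\eta>0$.

1. If $h<h_0$, then $\eta>0$, and $j_\tau\geq0$ by Lemma~\ref{ray}. So $\Phi'(h)>0$ by~\eqref{dc2} and~\eqref{partial}. If $h>h_0$, then $\eta<0$ and $j_\tau\leq0$. The ratio $\sn x/\sn\sigma$ now strictly decreases to $\sn\ell/\sn\sigma_0$, which reverses~\eqref{partial} for $\sigma_1=\sigma_0$. So $\Phi'(h)<0$.

2. Let $j_h(\varphi)=j(r_h(\varphi),\tau_h(r_h(\varphi)))$ be the integrand of $\Phi(h)$. Lemma~\ref{ray} gives $c\leq\int_0^{\varphi_h(r)}j_h\,d\varphi$. Along the curve defining $j_h$, the function $W$ is positive on an initial interval, and there $j_h$ increases. Beyond that interval, $W\leq0$ on the rest of each ray, so $j_h\geq P\geq0$. Hence $j_h$ can be negative only on an initial interval, and $c\leq\max\{0,\Phi(h)\}<C$.

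3. The function $j(s,0)$ increases with $s$. Suppose first that $j(h,0)\geq0$. By Lemma~\ref{ray}, $j(s,\cdot)\geq0$ for $h\leq s\leq R$. Hence $c(h,r,\tau)\geq0$, and we apply part 2 to $(\tilde h,r,\tau)$.

If $j(h,0)<0$, the last term in~\eqref{dc1} is positive throughout $(\tilde h,h)$. The integral in~\eqref{dc1} is nonnegative by~\eqref{partial}, because $\sn(\sigma_0-\sigma)/\cs\sigma$ decreases to zero. Hence $c(\tilde h,r,\tau)<c(h,r,\tau)$.
\end{proof}

\subsection{Transplantation to Voronoi cells}

We recall the standard structure of the Voronoi decomposition of $(X,m_1)$; see~\cite{BS} for the flat case and~\cite{Lutz} for the hyperbolic one. The points having more than one shortest path to $\{p_j\}$ form a finite graph with geodesic edges and vertices of valence at least three. Its complement consists of $n$ star-shaped discs. By Euler's formula it has at most $d/2$ edges.

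Each edge $\mathsf e$ is the common base of two mirror-symmetric triangles with apices in $\{p_j\}$, and these triangles tile $X$. Let $h_{\mathsf e}>0$ be their altitude. Parametrize $\mathsf e$ by the signed angle $\varphi$ at the apex, measured from the altitude, so that $r=r_{h_{\mathsf e}}(|\varphi|)$ on $\mathsf e$. Call $\mathsf e$ \emph{short} if $h_{\mathsf e}<h_0$ and \emph{long} otherwise.

At a vertex $z$, the shortest paths divide the full angle into angles $2\alpha_i$, each bisected by an edge with $\sn h_i=\sn r(z)\sin\alpha_i$. That edge \emph{ascends from $z$} if $\alpha_i\geq\pi/2$; this means that $r$ increases along the whole edge. In this case the other angles satisfy $\alpha_k<\pi-\alpha_i$. Consequently,
\begin{equation}\label{asc}
\text{at most one edge ascends from $z$, and its altitude is strictly the largest at $z$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{trans}]
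\emph{The phase.} We construct a continuous function $\tau$ on the graph with values in $[0,\theta]$. Put $\tau=\theta$ wherever $r\geq R$. Take the remaining vertices $z$ in the order of decreasing $r$. If no edge ascends from $z$, put $\tau(z)=\tau_*(r(z))$. If $\mathsf e$ ascends from $z$, let $z'$ be the other endpoint of the segment $\mathsf e\cap\{r\leq R\}$ and put
\begin{equation}\label{vertex}
\tau(z)=\max\bigl\{\tau_*(r(z)),\ \tau(z')-|\varphi(z')-\varphi(z)|\bigr\}.
\end{equation}
On each nondegenerate segment $\mathsf e\cap\{r\leq R\}=[z_1,z_2]$ put
\begin{equation}\label{edge}
\tau=\max\bigl\{0,\ \tau(z_1)-|\varphi-\varphi(z_1)|,\ \tau(z_2)-|\varphi-\varphi(z_2)|\bigr\}.
\end{equation}

We claim that $\tau(z_i)=\tau_*(r(z_i))$ if $\mathsf e$ is long, and that $(h_{\mathsf e},r(z_i),\tau(z_i))$ is admissible if $\mathsf e$ is short. This is clear except at the vertices where~\eqref{vertex} is used, and there we argue by induction. On a long edge, $\tau_*(r)$ is $1$-Lipschitz in $\varphi$ by~\eqref{slope}. So if the ascending edge is long, \eqref{vertex} gives $\tau(z)=\tau_*(r(z))$, and the claim holds for all edges at $z$. If the ascending edge is short, the second preservation property of admissible triples shows that
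\begin{equation}\label{short}
\tau(z)=\bigl(\tau(z')-|\varphi(z')-\varphi(z)|\bigr)_+
\end{equation}
and that this phase is admissible for that edge. By~\eqref{asc}, the other edges at $z$ are short, and the phase is admissible for them too. The claim is proved.

Formula~\eqref{edge} takes the prescribed values at $z_1$ and $z_2$. For a long edge this follows from the Lipschitz property, and for a short ascending edge from~\eqref{short}. On any other short edge, $\varphi(z_1)$ and $\varphi(z_2)$ have opposite signs, and admissibility gives $\tau(z_i)\leq|\varphi(z_i)|$. Thus $\tau$ is continuous.

\emph{The test function.} On the two triangles with base $\mathsf e$, in polar coordinates $(r,\varphi)$ at the apex, put
$$
\hat u(r,\varphi)=U(r,\tau(\varphi)).
$$
The definitions agree on all common sides, so $\hat u$ is a test function with $\hat u_j=U_p$. Since $|d\tau/d\varphi|\leq1$, the area of $X$ is $2d$, and the sum of the cone angles is $2d\theta$, we have
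$$
\mathcal S_X[\hat u]\leq2\sum_{\mathsf e}\int_{\mathsf e}J(r,\tau)\,d\varphi+2dA+2d\theta(B-2\kappa U_p).
$$
On the other hand,
$$
\mathcal S_T[U]=C+\int_0^\theta b\,d\tau+A|T|+\theta(B-2\kappa U_p).
$$
On each edge, $\tau$ takes every value in $(0,\theta)$ at most twice, and with slope $\pm1$. Hence $\int_{\mathsf e}b(\tau)\,d\varphi\leq2\int_0^\theta b\,d\tau$. In view of~\eqref{Jj}, it remains to prove that
\begin{equation}\label{sum}
\sum_{\mathsf e}I_{\mathsf e}\leq dC,\qquad I_{\mathsf e}:=\int_{\mathsf e}j(r,\tau)\,d\varphi,
\end{equation}
with equality only for equilateral pairs.

\emph{The count.} We bound each $I_{\mathsf e}$ by the sum of two charges placed at the ends of $\mathsf e$. The part of $\mathsf e$ where $r>R$ contributes negatively. If $r\geq R$ on all of $\mathsf e$, both charges are $0$. For the other edges we proceed as follows.

If $\mathsf e$ is long, then~\eqref{edge} and~\eqref{slope} give $\tau_{h_{\mathsf e}}(r)\leq\tau\leq\tau_*(r)$ on $[z_1,z_2]$. By Lemma~\ref{ray}, the integrand of $\Phi(h_{\mathsf e})$ is nonnegative and dominates $j(r,\tau)$. Hence $I_{\mathsf e}\leq2\Phi(h_{\mathsf e})\leq2C$, and we place the charge $C$ at each end. Here $I_{\mathsf e}=2C$ only if $h_{\mathsf e}=h_0$ and $\mathsf e$ is exactly the segment $|\varphi|\leq\theta$.

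If $\mathsf e$ is short, place the charge $c(h_{\mathsf e},r(z_i),\tau(z_i))$ at the end corresponding to $z_i$, with a minus sign if $\mathsf e$ ascends from $z_i$. By~\eqref{edge} and~\eqref{short}, the two charges add up to the integral of $j$ over $[z_1,z_2]$.

A charge taken with the plus sign is less than $C$ by part 2 of Lemma~\ref{cost}. A charge taken with the minus sign can be paired with the charge of another end at the same vertex. By~\eqref{asc}, that end belongs to a short edge of smaller altitude and has the plus sign. The sum of the pair is less than $C$ by part 3 of Lemma~\ref{cost}. Since there are at most $d$ ends and $C>0$, this proves~\eqref{sum}.

If equality holds, then the graph is trivalent and every edge is the segment $|\varphi|\leq\theta$ with $h_{\mathsf e}=h_0$. The surface is therefore tiled by $2d$ copies of $T$. The six copies around each Voronoi vertex form an equilateral triangle, so $(X,\pmb N)$ is equilateral.
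\end{proof}

\section{Anomaly formula and maxima of the determinant}\label{S4}

We now prove Theorem~\ref{main}. Take $N_j=N$, $\theta_1=\pi(\beta+1)/N\leq\pi/6$, and $\theta_2=\pi/N$. Then $m_1$ is the conical metric and $m_2$ is the smooth one. If $g=0$, then $\pi/6<\theta_2\leq\pi/3$, and $m_2$ is any round conformal metric of area $2d$.

Write $u=\beta\log r_2+\phi_j+o(1)$ near $p_j$, where $r_2$ is the $m_2$-distance to $p_j$. For metrics of equal area, Kalvin's anomaly formula~\cite[Theorem~1.1]{KJFA} states that
$$
\log\frac{\det\Delta_\beta}{\det\Delta_0}=-\frac1{12\pi}\Bigl(K_1\int_Xu\,dA_1+K_2\int_Xu\,dA_2\Bigr)+\frac\beta{6(\beta+1)}\sum_j\phi_j-n\,\mathcal C(\beta).
$$
Since $r\sim e^{\phi_j}r_2^{\beta+1}/(\beta+1)$, we have $u_j=(\phi_j+\beta\log(\beta+1))/(\beta+1)$. Therefore
\begin{equation}\label{anomaly}
\log\frac{\det\Delta_\beta}{\det\Delta_0}=\frac d{6\pi}L_X(\theta_1,\theta_2)-n\,\mathcal C(\beta)-\frac{n\beta^2\log(\beta+1)}{6(\beta+1)}.
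\end{equation}
For an equilateral pair we may take for $m_2$ the pullback of the metric of $T_{\pi/N}$. Then $L_X=\Lambda$, and equality holds in~\eqref{ineq}.

Assume from now on that the pair is not equilateral, and put $\mathcal D=\Lambda-L_X$. We have to show that $\mathcal D(\theta_1,\pi/N)>0$. For $g\geq1$ this is Theorem~\ref{action}, because $N\geq6$. For $g=0$ we have $K_2>0$, and the right side of~\eqref{var} can be negative. We first treat flat spheres.

\begin{lemma}\label{flat}
If $g=0$, then $\mathcal D(\pi/6,\pi/N)>0$.
\end{lemma}

\begin{proof}
We are in case (b), with $2dK_2=4\pi$. Onofri's inequality~\cite{On,OPS} states that on a round sphere
$$
\log\operatorname{mean}e^{-2f}\leq\frac1{4\pi}\int|\nabla f|^2dA-2\operatorname{mean}f,\qquad f\in H^1 .
$$
Together with~\eqref{var}, it gives $\mathcal S_X[u]\leq\mathcal S_X[\hat u]$ for every test function satisfying
\begin{equation}\label{area}
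\int_Xe^{-2\hat u}dA_1=2d .
\end{equation}

Let $\hat u_s$ be the test function of Proposition~\ref{trans} for the triangle dilated by the factor $s>0$. By~\eqref{vertex} and~\eqref{edge}, it is pointwise continuous in $s$. The dilation replaces $U(z)$ by $U(z/s)+\log s$, where $z$ is the position vector from $p$. Hence $e^{-2\hat u_s}=O(s^{-2})$ uniformly, and $e^{-2\hat u_s}=s^{-2}e^{-2U(v)}$ where $r\geq sR$. The integral in~\eqref{area} is thus continuous in $s$, tends to $\infty$ as $s\to0$, and tends to $0$ as $s\to\infty$. We choose $s$ so that~\eqref{area} holds.

Let $U$, $A$, and $\mathcal S_T[U]$ refer to the unit area triangle. The vector field
$$
\bigl(|\nabla U|^2+F(U)\bigr)z-2(z\cdot\nabla U)\nabla U
$$
has divergence $2F(U)=-2\nabla^2U$, whose integral over $T$ is $-2\theta\kappa$. Its outward flux is $h_0\ell A=2A$ through $ov$, zero through the other sides, and $\theta\kappa^2+o(1)$ through a small arc around $p$. Hence
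$$
2A=-\theta\kappa(\kappa+2)<0 .
$$
Under the dilation, $A$ becomes $s^{-2}A$. The renormalized integral in $\mathcal S_T[U]$ increases by $\theta\kappa^2\log s$, and $U_p$ increases by $(\kappa+1)\log s$. So $\mathcal S_T[U]$ increases by $2A\log s$. Proposition~\ref{trans} now gives
$$
\frac1{2d}\mathcal S_X[u]\leq\frac1{2d}\mathcal S_X[\hat u_s]<\mathcal S_T[U]+A\bigl(s^{-2}-1-\log s^{-2}\bigr)\leq\mathcal S_T[U].
$$
By~\eqref{SL}, this is the assertion.
\end{proof}

\begin{lemma}\label{mono}
For every $(X,\pmb N)$, the function $\delta=\lambda_X-\lambda$ is nonincreasing on $(0,\pi/6]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{cocycle} and Theorem~\ref{action},
\begin{equation}\label{deficit}
\mathcal D(t_1,t_2)=2\int_{t_1}^{t_2}t\bigl(\delta(t_1)-\delta(t)\bigr)dt\geq0\qquad(0<t_1<t_2\leq\pi/6).
\end{equation}
Suppose that $\delta(t_0)<\delta(t_2)$ for some $t_0<t_2$. Let $t_1$ be the last point of $[t_0,t_2]$ at which $\delta=\delta(t_0)$. Then the integral is negative, a contradiction.
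\end{proof}

Finally, let $g=0$ and $\theta_1<\pi/6$. Subtract~\eqref{coc} from the same identity for the triangle. We obtain
$$
\mathcal D\Bigl(\theta_1,\frac\pi N\Bigr)=\mathcal D\Bigl(\theta_1,\frac\pi6\Bigr)+\mathcal D\Bigl(\frac\pi6,\frac\pi N\Bigr)+\Bigl(\frac{\pi^2}{N^2}-\frac{\pi^2}{36}\Bigr)\Bigl(\delta(\theta_1)-\delta\Bigl(\frac\pi6\Bigr)\Bigr).
$$
The first two terms are positive by Theorem~\ref{action} and Lemma~\ref{flat}, and the third is nonnegative by Lemma~\ref{mono}. Theorem~\ref{main} is proved.

\section{Examples and applications}\label{S5}

\subsection{Platonic surfaces}

\begin{corollary}\label{Platonic}
Let $n=4$, $6$, or $12$, and let $-1<\beta\leq-2/n$. Among the constant curvature spheres of given area with $n$ conical singularities of order $\beta$, the determinant is maximal on the regular tetrahedron, octahedron, or icosahedron, respectively. The maximizer is unique up to isometry.
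\end{corollary}

\begin{proof}
The determinant $\det\Delta_0$ is a constant, and $N=3,4,5$. For an equilateral pair, the pullback of the metric of $T_{\pi/N}$ is a round metric tessellated by reflections of the $(2,3,N)$-triangle. This tessellation is unique up to isometry, and the points $p_j$ are the vertices of the corresponding Platonic solid.
\end{proof}

\begin{example}[Octahedron]
The maximal values in Corollary~\ref{Platonic} are those found in~\cite[Section~5]{KBelyi}. For instance, the surface of any convex Euclidean polyhedron of area $4\pi$ with six vertices of total angle $4\pi/3$ satisfies
$$
\log\det\Delta\leq6\zeta_R'(-1)+\frac{35}{24}\log\frac43-\frac{13}2\log\Gamma\Bigl(\frac23\Bigr)+\frac{13}4\log\pi,
$$
with equality only for the regular octahedron.
\end{example}

For the other values of $n$ in genus zero, $N$ is not an integer and~\eqref{ineq} is strict. In particular, the theorem does not decide whether the cube or the dodecahedron is extremal.

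\subsection{Surfaces of higher genus and Belyi curves}

For $g\geq1$, a triangulation with $n$ vertices of equal valence exists whenever $N=6+12(g-1)/n$ is an integer~\cite{EEK}; loops and multiple edges are allowed. Thus the bound~\eqref{ineq} is attained if and only if $n$ divides $12(g-1)$.

\begin{example}[Modular and Hurwitz curves]
Each of the following pointed curves is a global maximizer of $\det\Delta_\beta/\det\Delta_0$ on its moduli space $\mathcal M_{g,n}$, for all $\beta\in(-1,0)$:
\begin{itemize}
\item the modular curve $X(N)$, $N\geq6$, with its cusps as marked points;
\item any Hurwitz curve, such as Klein's quartic, with its $12(g-1)$ points whose stabilizers have order $7$;
\item the Bolza curve with its six Weierstrass points;
\item the Fermat curve of degree $k\geq3$ with its $3k$ points on the coordinate lines.
\end{itemize}
The required Belyi functions are the Galois coverings of the sphere of types $(2,3,N)$, $(2,3,7)$, $(2,3,8)$, and $(2,3,2k)$.
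\end{example}

\begin{corollary}
Fix $0<\theta_1<\theta_2\leq\pi/6$. A compact Riemann surface $X$ can be defined over $\overline{\mathbb Q}$ if and only if $L_X(\theta_1,\theta_2)$ attains the universal upper bound $\Lambda(\theta_1,\theta_2)$ for some divisor $\pmb N$ on $X$.
\end{corollary}

\begin{proof}
By Belyi's theorem~\cite{Belyi}, $X$ is defined over $\overline{\mathbb Q}$ if and only if it carries a nonconstant meromorphic function $f$ ramified only over $0,1,\infty$. Given such an $f$, the polar divisor of $4(f^2-f+1)^3/(27f^2(f-1)^2)$ makes $X$ equilateral. It remains to apply Theorem~\ref{action}.
\end{proof}

\subsection{Green energy}

Let $g\geq1$, and give $X$ the smooth metric of area $2d$ and constant curvature $K\leq0$. Let $G$ be the Green function of $\Delta_0-2K$ on functions of mean zero. Define $G_j$ by $G(z,p_j)=-\frac1{2\pi}\log\operatorname{dist}(z,p_j)+G_j+o(1)$.

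\begin{corollary}
With $N=d/n$ and $\theta=\pi/N$, we have
$$
\frac1n\Bigl(\sum_{j\neq k}G(p_j,p_k)+\sum_jG_j\Bigr)\geq-\frac{\theta^2\lambda'(\theta)+1}{2\pi}.
$$
Equality holds for equilateral pairs.
\end{corollary}

\begin{proof}
Write $m_t=e^{-2u}m_\theta$, and differentiate~\eqref{asym}, \eqref{Liou}, and the area condition at $t=\theta$. We find $\partial_tu=2N\sum_jG(\cdot,p_j)$. By~\eqref{ubar}, the left side of the inequality equals $-(\theta^2\lambda_X'(\theta)+1)/(2\pi)$. Lemma~\ref{mono} gives $\lambda_X'\leq\lambda'$. For equilateral pairs $\delta$ is constant by~\eqref{deficit}.
\end{proof}

For $g=1$ this says that the triangular lattice minimizes the renormalized Coulomb energy among all periodic configurations of given density. That case is known~\cite{OAI,MS2}; the proof above does not use a computer. For $g\geq2$ the corollary is its analogue for closed hyperbolic surfaces.

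\end{document}
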